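\documentclass{amsart}
\usepackage{amssymb, enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{theorem}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\CC{\mathbb{C}}
\def\GG{\mathbb{G}}
\def\KK{\mathbb{K}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\sQ{{}^*\QQ}
\def\sN{{}^*\NN}
\def\calA{\mathcal{A}}
\def\calD{\mathcal{D}}
\def\calG{\mathcal{G}}
\def\bn{\mathbf{n}}
\def\rk{\operatorname{rk}}
\def\td{\operatorname{trdeg}}
\def\ord{\operatorname{ord}}
\def\nul{\operatorname{nul}}

\begin{document}
\title{Regular sequences of power sums in four or more variables}
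\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study when $n$ power sums in $n$ variables form a regular sequence. For every $n$, we give a necessary and sufficient condition, in terms of roots of unity, that is valid for all exponents outside a hypersurface. We prove the four-variable conjecture of Conca, Krattenthaler, and Watanabe with at most finitely many exceptions, and determine all regular sequences of three power sums in four variables.
\end{abstract}
\maketitle

\section{Introduction}

Consider the power sums $p_a:=x_1^a+\dots+x_n^a$ in $S:=\CC[x_1,\dots,x_n]$. Given a finite set $A$ of positive integers, write $p_A$ for the sequence of the $p_a$ with $a\in A$. Regularity of $p_A$ is unaffected if $\CC$ is replaced by another field of characteristic zero, or if $A$ is multiplied by a positive integer. Conca, Krattenthaler, and Watanabe~\cite{CKW} raised the following:

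\begin{problem}
\label{problem}
For which sets $A$ of $n$ positive integers is $p_A$ a regular sequence in $S$? Equivalently, when is the origin the only common zero of $p_A$?
\end{problem}

\begin{remark}
\label{remark:intro}
There are two visible sources of common zeros.
\begin{enumerate}[\quad\rm(1)]
\item By a \emph{block} we mean a nonempty tuple $(\zeta_1,\dots,\zeta_k)$ of roots of unity. An integer $a$ \emph{annihilates} the block if $\zeta_1^a+\dots+\zeta_k^a=0$. If $|A|=n$ and $p_A$ is regular, then $A$ has the following property:
\begin{quote}
$(*)$ Given $m\ge1$ blocks of total length at most $n$, at most $n-m$ elements of $A$ annihilate all of them.
\end{quote}
To see this, multiply the blocks by indeterminates $t_1,\dots,t_m$, concatenate them, and pad with zeros. If $(*)$ fails, then fewer than $m$ of the $p_a$ become nonzero forms in $t_1,\dots,t_m$, and these have a nontrivial common zero. A special case is \cite[Lemma~2.6]{CKW}.

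\item There are also identities of low degree. For $n=4$ one has $p_5\in(p_1,p_2)$, and hence $p_{5d}\in(p_d,p_{2d})$ for each $d$; see \cite[Remark~2.16]{CKW}.
\end{enumerate}
\end{remark}

We prove in \S\ref{section:general} that, for every $n$, condition $(*)$ is also sufficient as long as the exponents avoid a hypersurface depending only on $n$. This answers Problem~\ref{problem} for all but $O(N^{n-1})$ of the $n$-element subsets of $\{1,\dots,N\}$.

For $n=4$ a complete answer has been proposed. Here $\nu_p$ is the $p$-adic valuation.

\begin{conjecture}[{\cite[Conjecture~2.15]{CKW}, \cite[Conjecture~1.4]{CSS}}]
\label{conjecture}
Let $n=4$, and let $A$ consist of four positive integers with greatest common divisor $1$. The sequence $p_A$ is regular precisely when
\begin{enumerate}[\quad\rm(1)]
\item $24$ divides the product of the elements of $A$,
\item $\nu_2$ takes at least two different positive values on $A$, and
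\item no subset of $A$ has the form $\{d,2d,5d\}$.
\end{enumerate}
\end{conjecture}

These conditions are known to be necessary. In \S\ref{section:four} we prove that they are sufficient, except possibly for finitely many sets $A$. One ingredient is the classification, without exceptions, of regular sequences of three power sums in four variables. It is given in \S\ref{section:three}, and answers a question of Kumar~\cite{Ku} that corrects a conjecture in \cite{KM}. Our arguments do not compute the hypersurface or the finite exceptional set, so Conjecture~\ref{conjecture} is not settled in full.

Earlier work has concentrated on $n=3$, where it was conjectured in \cite{CKW} that exponents with greatest common divisor $1$ give a regular sequence exactly when $6$ divides their product. Conca, Singh, and Soundararajan~\cite{CSS} proved this when the least exponent is $1$, and up to finitely many exceptions for each fixed least exponent; see also \cite{MSW,Ab}. For $n\ge4$, the positive results on Problem~\ref{problem} that we know concern special families, such as the arithmetic progressions of \cite[Proposition~2.9]{CKW} and \cite[Theorem~2.4]{Ch}.

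A common zero of $p_A$ solves $n$ equations in $n-1$ projective unknowns, so it is an unlikely intersection. Overdetermined sparse systems were studied from this viewpoint in \cite{ALS}, conditionally on an effective version of the conjecture of Zilber~\cite{Zi}, Pink~\cite{Pi}, and Bombieri, Masser, and Zannier~\cite{BMZ}. The tool that we need, Theorem~\ref{theorem:rank}, is a form of that conjecture for tori. It is known for curves~\cite{Mau}, and off the anomalous locus by work of Habegger~\cite{Ha}. The analogue for abelian varieties is announced in \cite{OA}; we use nothing from that work. We know of no published proof for tori in general (cf.\ \cite[Conjecture~5.1]{DE}), so \S\ref{section:rank} supplies one.

\section{Power sums in $n$ variables}
\label{section:general}

\begin{theorem}
\label{theorem:general}
For each $n$ there is a nonzero polynomial $\Phi_n\in\ZZ[X_1,\dots,X_n]$ with the following property. If $A=\{a_1<\dots<a_n\}$ and $\Phi_n(a_1,\dots,a_n)\neq0$, then $p_A$ is a regular sequence if and only if $A$ satisfies $(*)$.
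\end{theorem}

We first illustrate the criterion. Recall Mann's theorem \cite{Mann}: if at most $n$ roots of unity sum to zero and no proper subsum vanishes, then the ratio of any two of them has order dividing the product of the primes $p\le n$.

\begin{example}
(1) Checking $(*)$ is a finite task. Put $N:=n!\,a_1\cdots a_n$. By Mann's theorem, the entries of a block occurring in a minimal vanishing subsum lie in one coset of the group of $N$-th roots of unity. Rescaling each coset, we need only consider blocks of $N$-th roots of unity.

(2) Suppose $\nu_p(a_1)<\dots<\nu_p(a_n)$ for every prime $p\le n$. We claim that $(*)$ holds. Put $a_{n+1}:=n!\,a_n$. Given $m$ blocks, call two entries of the same block $j$-equivalent if the $a_j$-th power of their ratio has order prime to $n!$. The number of classes does not increase with $j$, and lies between $m$ and $n$. By Mann's theorem it drops from $j$ to $j+1$ whenever $a_j$ annihilates the blocks, which proves the claim. Hence, for every $n$, a positive proportion of the $n$-element sets $A$ give regular sequences.
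\end{example}

It is convenient to encode a sequence of counterexamples as one point. Fix a nonprincipal ultrafilter on $\NN$, and write ${}^*X$ for the ultrapower of $X$. Elements of $X\subseteq{}^*X$ are \emph{standard}. An \emph{internal} object is a sequence of ordinary ones, and statements about it are checked at almost all indices. Unless called internal, polynomials, varieties, and transcendence degrees have their ordinary meaning.

The field $\KK:={}^*\overline{\QQ}$ is abstractly isomorphic to $\CC$. A nonstandard element of $\sQ$ is transcendental over $\QQ$. The \emph{locus} of a point over an algebraically closed subfield of $\KK$ is the smallest variety defined over that subfield that contains the point.

Let $\mu\subset\KK^\times$ be the ultrapower of the group of roots of unity. Then $\calG:=\KK^\times/\mu$ is a vector space over $\sQ$, which we write additively. We use $\rk$ for the dimension of a $\sQ$-span in $\calG$. The following is proved in \S\ref{section:rank}.

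\begin{theorem}
\label{theorem:rank}
If $w_1,\dots,w_N\in\KK^\times$ are multiplicatively independent over $\ZZ$, then
\[
\td_\QQ\QQ(w_1,\dots,w_N)+\rk(w_1,\dots,w_N)\ \ge\ N.
\]
\end{theorem}

Let $\Omega$ be the algebraic closure of $\QQ(\mu)$ in $\KK$. For a finite-dimensional $\QQ$-subspace $E\subset\calG$, let $\Omega(E)$ be the algebraic closure of the field generated over $\Omega$ by representatives of $E$. Put $\td E:=\td_\Omega\Omega(E)$ and, following Zilber, consider
\[
\delta(E):=\dim_\QQ E-\td E.
\]
Clearly $\delta$ is nondecreasing, and $\delta(E+E')\ge\delta(E)+\delta(E')$ when $E\cap E'=0$.

\begin{lemma}
\label{lemma:defect}
One has $\delta(E)\le\rk E$.
\end{lemma}

\begin{proof}
Let the tuple $w$ represent a basis of $E$. Choose a finite algebraically independent tuple $\zeta$ from $\mu$ such that $w$ has the same transcendence degree over $\QQ(\zeta)$ as over $\Omega$. Apply Theorem~\ref{theorem:rank} to $(\zeta,w)$.
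\end{proof}

Suppose $P\neq0$ is a common zero over $\KK$ of the $p_{a_j}$, where $a_j\in\sN$. We delete the zero coordinates of $P$ and scale so that one coordinate is $1$. Let $E_0\subset\calG$ be the $\QQ$-span of the coordinates, and set
\[
\ell:=\dim_\QQ E_0,\qquad r:=\rk E_0,\qquad E_j:=a_jE_0.
\]
The kernel $W$ of $E_0\otimes_\QQ\sQ\to\calG$ has dimension $\ell-r$, and Lemma~\ref{lemma:defect} gives $\delta(\sum_jE_j)\le r$.

\begin{proof}[Proof of Theorem~\ref{theorem:general}]
Necessity is Remark~\ref{remark:intro}. Suppose that the tuples that satisfy $(*)$ but are not regular lie on no hypersurface. Enumerate the nonzero integer polynomials, and choose such a tuple at which none of the first $k$ vanishes, along with a nontrivial algebraic common zero. Letting $k$ vary gives algebraically independent $a_1,\dots,a_n\in\sN$ satisfying $(*)$, and a point $P$ as above.

Group the coordinates of $P$ according to their classes in $\calG$. If there are $m$ groups, then $\ell\le m-1$, and each group is a scalar multiple of an internal block. Let $J$ be the set of $j$ for which $a_j$ does not annihilate all these blocks. By $(*)$ we have $|J|\ge m$. For $j\in J$, the equation $p_{a_j}(P)=0$ is a nontrivial $\Omega$-linear relation among representatives of distinct elements of $E_j$. Thus $\delta(E_j)\ge1$.

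Let $B$ be the set of $j$ with $E_j\cap\sum_{i<j}E_i\neq0$, the sum being over $i\ge1$. Then
\[
|J|-|B|\ \le\ \delta(E_1+\dots+E_n)\ \le\ r.
\]
Each $j\in B$ yields an element $\sigma_j=\sum_{i\le j}u_{ij}\otimes a_i$ of $W$, with $u_{ij}\in E_0$ and $u_{jj}\neq0$. These elements are linearly independent. Indeed, the span of the $\sigma_i$ with $i<j$ is defined over $\QQ(a_1,\dots,a_{j-1})$, a field that does not contain $a_j$. If this span contained $\sigma_j$, it would contain $u_{jj}\otimes1$, which is not in $W$. (A related argument appears in \cite{BKW}.) Hence $|B|\le\ell-r$, so $|J|\le\ell\le m-1$, a contradiction.
\end{proof}

\section{Three power sums in four variables}
\label{section:three}

Three distinct power sums always form a regular sequence when $n\ge5$, by \cite[Theorem~2.3]{CSS}. Kumar \cite{Ku} proved the following for triples containing $d$ and $kd$ with $2\le k\le5$, and asked whether it holds in general.

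\begin{theorem}
\label{theorem:three}
Let $n=4$ and $0<a<b<c$. Then $p_a,p_b,p_c$ fails to be a regular sequence if and only if $\nu_2(a)=\nu_2(b)=\nu_2(c)$ or $(a,b,c)=(a,2a,5a)$.
\end{theorem}

We shall need slightly more. We identify $\GG_m^3$ with the complement of the coordinate planes in $\PP^3$.

\begin{lemma}
\label{lemma:curve}
Let $C\subset\PP^3$ be an irreducible curve on which $p_a$ vanishes for all $a$ in a set $A$ with $|A|\ge2$. Suppose that no $x_i^a+x_j^a$, with $a\in A$ and $i\neq j$, vanishes on $C$.
\begin{enumerate}[\quad\rm(1)]
\item The curve $C$ meets $\GG_m^3$, and $C\cap\GG_m^3$ lies in no coset of a proper subtorus.
\item If $|A|=3$, then $A=\{d,2d,5d\}$ for some $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Plane Fermat curves of different degrees share no component, so $C$ lies in no coordinate plane. Consider a branch of $C$, with parameter $\tau$, centered on a coordinate plane. Let $w_i$ be the order of $x_i$ along it, normalized so that $\min w_i=0$. At least two of the $w_i$ are zero.

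Suppose that $w_1=w_2=0<w_3\le w_4$, and put $t:=x_2/x_1$. Then $t(0)^a=-1$ for $a\in A$, so $t$ is nonconstant and $\ord(x_1^a+x_2^a)=\ord(t-t(0))$ is independent of $a$. On the other hand,
\[
\ord(x_3^a+x_4^a)=aw_3+\epsilon_a.
\]
Here $\epsilon_a=0$, unless $w_3=w_4$ and $s:=x_4/x_3$ satisfies $s(0)^a=-1$, in which case $\epsilon_a=\ord(s-s(0))$. The two orders must agree for all $a\in A$. This forces $|A|=2$ and $w_3=w_4$.

(1) By the above, each vector $(w_i)\in\RR^4/\RR(1,1,1,1)$ is a multiple of a unit vector or of a sum of two unit vectors. A character of $\GG_m^3$ is constant on $C$ exactly when it is orthogonal to all of these vectors. If they span at most a plane, then, after permuting the variables, either $x_4/x_3$ or $x_1x_4/(x_2x_3)$ is a constant $\gamma$ on $C$.

In the first case, $C$ lies on the plane curves $x_1^a+x_2^a+(1+\gamma^a)x_3^a=0$. These are smooth since $1+\gamma^a\neq0$, and they have different degrees, which is impossible. In the second case, write the points of $C$ as $(1,s,t,\gamma st)$, so that
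\[
(1+s^a)+t^a(1+\gamma^as^a)=0\qquad\text{for }a\in A.
\]
If $\gamma^a=1$, the left side is $(1+s^a)(1+t^a)$, which is excluded by hypothesis. Otherwise it is irreducible by Eisenstein's criterion, and again $C$ cannot lie on two of these curves.

(2) Let $A=\{a<b<c\}$. We may take a branch with $w_1=w_2=w_3=0$ and $w:=w_4>0$. After rescaling, write $x_i=\alpha_i\exp(\eta_i)$ for $i\le3$, where $\alpha_1=1$, $\eta_i\in\tau\CC[[\tau]]$, and $\eta_1+\eta_2+\eta_3=0$. For $m\in A$ we have $\sum\alpha_i^m=0$ and
\begin{equation}
\label{equation:branch}
\sum_{i=1}^3\alpha_i^m\big(\exp(m\eta_i)-1\big)=-x_4^m.
\end{equation}
Let $k$ be the order of the vector $\eta$. The case $m=a$ gives $k\le aw$. Hence $\alpha^b$ and $\alpha^c$ are orthogonal to the leading coefficient of $\eta$, as well as to $(1,1,1)$. It follows that $\alpha^b=\alpha^c$, so the $\alpha_i$ are roots of unity. Thus $\alpha^b=\alpha^c=X:=(1,\omega,\omega^2)$ for a primitive cube root of unity $\omega$, and $\alpha^a$ is $X$ or $\overline X$.

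Write $\eta=u\overline X+zX$, so that $\ord u>k=\ord z$. For $m=b,c$, equation \eqref{equation:branch} reads
\[
3u+\tfrac32mz^2+O(\tau^{3k})=-x_4^m/m.
\]
Subtracting, we find that $\frac32(c-b)z^2$ and $x_4^b/b$ have the same leading term. In particular $2k=bw$ and $u=O(\tau^{2k})$. If $\alpha^a=X$, then \eqref{equation:branch} gives $aw\ge2k$, which is false. So $\alpha^a=\overline X$, and $3az$ has the same leading term as $-x_4^a$. Therefore $b=2a$ and $\frac32(c-2a)/(9a^2)=1/(2a)$, that is, $c=5a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:three}]
If the three valuations equal $k$ and $\zeta^{2^k}=-1$, then the power sums vanish on the line of points $(s,\zeta s,t,\zeta t)$. The other case is Remark~\ref{remark:intro}\,(2).

Conversely, if the sequence is not regular, it vanishes on an irreducible curve $C$. By Lemma~\ref{lemma:curve} we may assume that $x_1^m+x_2^m$, and so also $x_3^m+x_4^m$, vanishes on $C$ for one of the exponents $m$. Then $C$ is a line $(s,\zeta s,t,\zeta't)$. Thus $\zeta^a=\zeta^b=\zeta^c=-1$, and the three valuations agree.
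\end{proof}

\section{Four power sums in four variables}
\label{section:four}

\begin{theorem}
\label{theorem:four}
Conjecture~\ref{conjecture} holds for all but finitely many sets $A$.
\end{theorem}

The next lemma disposes of the degenerate zeros, with no exceptions.

\begin{lemma}
\label{lemma:degenerate}
Suppose that $\gcd A=1$ and that $A$ satisfies conditions \emph{(1)} and \emph{(2)} of Conjecture~\ref{conjecture}. Let $P\in\overline{\QQ}^4$ be a nontrivial common zero of $p_A$. Then $P$ has at least three nonzero coordinates, and their ratios are not all roots of unity. Moreover, for $a\in A$, no nonempty proper subsum of the nonzero terms of $p_a(P)$ vanishes.
\end{lemma}

\begin{proof}
The function $\nu_2$ takes at least three values on $A$. Note that if $\zeta^a=-1$, then the order of $\zeta$ has $2$-adic valuation $\nu_2(a)+1$. This excludes points with only two nonzero coordinates.

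If there are exactly three, then no proper subsum vanishes. If their ratios were roots of unity, then for each $a\in A$ their $a$-th powers would be proportional to the three cube roots of unity. Since $\gcd A=1$, the ratios would be cube roots of unity themselves, and no $a\in A$ could be a multiple of $3$.

Now let all four coordinates be nonzero, and suppose first that their ratios are roots of unity. Four roots of unity with sum zero form two opposite pairs. So, for each $a\in A$, one of $x_1/x_2$, $x_2/x_3$, $x_3/x_1$ has $a$-th power $-1$. The product of these ratios is $1$, so the $2$-adic valuations of their orders are not all distinct. Thus $\nu_2$ takes at most two values on $A$, a contradiction.

It remains to exclude $P=(1,\zeta,t,\zeta't)$, where $\zeta^a=\zeta'^a=-1$ for some $a\in A$, and $t$ is not a root of unity. Choose $b<c$ in $A$ with $\nu_2(a),\nu_2(b),\nu_2(c)$ distinct. Then
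\[
t^m=-\frac{1+\zeta^m}{1+\zeta'^m}\qquad\text{for }m=b,c.
\]
The right side has height at most $\log2$, and is a root of unity times a totally real number. With $g:=\gcd(b,c)$, it follows that $t^g$ is a root of unity times a totally real number other than $0,\pm1$. By Schinzel's theorem \cite{Sc}, such a number has height at least $\frac12\log\frac{1+\sqrt5}2>0.24$. Hence $c/g<3$, so $c=2b$.

Put $u:=\zeta^b+\zeta^{-b}$ and $u':=\zeta'^b+\zeta'^{-b}$; neither is $0$ or $-2$. The identity $t^{c}=(t^b)^2$ becomes
\[
(1+u)(1+u')=1.
\]
All conjugates of $1+u'$ lie in $(-1,3]$, so all conjugates of $u$ are at least $-2/3$. A root of unity whose order is not $1,4,6$, or $10$ has a conjugate with real part at most $-1/2$. The first three orders give $u=2,0,1$, which are impossible since $u\neq0$ and $1+u$ is a unit. So $\zeta^b$ has order $10$. Then $\zeta^{5b}=-1$ and $\nu_2(b)=\nu_2(a)$, a contradiction.
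\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:four}]
Suppose there are infinitely many exceptions. They give $a_1,\dots,a_4\in\sN$ satisfying conditions (1)--(3), and a common zero $P$ as in Lemma~\ref{lemma:degenerate}. Since the exceptions have greatest common divisor $1$, we may assume that $t:=a_2/a_1$ is nonstandard.

We use the notation $E_0,E_j,\ell,r,W$ of \S\ref{section:general}, so that $1\le r\le\ell\le3$. Put $E:=E_1+\dots+E_4$, and recall that $\delta(E)\le r$. The points $Q_j:=P^{a_j}$ lie on the hyperplane $\Pi$, in $\PP^2$ or $\PP^3$, where the sum of the coordinates is zero. We begin with three observations.

\medskip
(a) \emph{If $F\subset\calG$ is a finite-dimensional $\QQ$-subspace and $E_j\not\subseteq F$, then $\delta(F+E_j)>\delta(F)$.} Otherwise, representatives of a basis of $E_j$ modulo $F$ are algebraically independent over $\Omega(F)$. Writing the coordinates of $Q_j$ as monomials in these, with coefficients in $\Omega(F)$, produces a vanishing proper subsum.

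Since $t$ is transcendental, it does not preserve the finite-dimensional space $E_1$. So (a) gives $\delta(E_1)\ge1$ and $\delta(E_1+E_2)\ge2$. In particular $r\ge2$.

\medskip
(b) \emph{If $E_j\subseteq E_1+E_2$, then $a_j\in\QQ a_1+\QQ a_2$.} Choose endomorphisms $\varphi,\psi$ of $E_0$ with $a_ju=a_1\varphi(u)+a_2\psi(u)$ for $u\in E_0$. The endomorphism $a_j/a_1-\varphi-t\psi$ of $E_0\otimes\sQ$ has image in $W$, so its kernel has dimension at least $r\ge2$. Thus $a_j/a_1$ is a multiple root of the characteristic polynomial of $\varphi+t\psi$. That polynomial has degree at most three, so the root lies in $\QQ(t)$. It is integral over $\QQ[t]$ and grows at most linearly, so it lies in $\QQ+\QQ t$.

\medskip
(c) \emph{Suppose $\ell=3$, and let $i\neq j$. Let $a_j=\alpha a_i+b$ with $\alpha\in\QQ^\times$. Then $Q_i$ does not have transcendence degree $2$ over $\Omega(bE_0)$.} Otherwise, as $\partial$ runs over the derivations over $\Omega(bE_0)$, the vectors $\partial\log Q_i$ fill the orthogonal complement of $Q_i$, modulo $(1,1,1,1)$. They are also orthogonal to $Q_j$, since $\partial\log Q_j=\alpha\,\partial\log Q_i$ and $Q_j\in\Pi$. Hence $Q_i=Q_j$ in $\PP^3$, and the ratios of the coordinates of $P$ lie in $\mu$. This contradicts Lemma~\ref{lemma:degenerate}.

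\medskip
Suppose that $a_1,a_2,a_3$ are linearly independent over $\QQ$. By (a) and (b) we have $\delta(E_1+E_2+E_3)\ge3$. So equality holds, $r=\ell=3$, $W=0$, and $E_4\subseteq E_1+E_2+E_3$. Thus $a_4$ is a rational combination of $a_1,a_2,a_3$, while $(Q_1,Q_2,Q_3)$ has transcendence degree $9-3=6$ over $\Omega$. This contradicts (c). Therefore $a_3,a_4\in\QQ a_1+\QQ a_2$, and $E=E_i+E_j$ whenever $a_i/a_j$ is nonstandard.

\medskip
Case $\ell=2$. Here $r=2$ and $W=0$, so $\dim E=4$ and $\td E=2$. Each $E_j$ has transcendence degree at most $1$. So $Q_1$ and $Q_2$ are independent generic points of two curves over $\Omega$. These curves are not cosets, since no proper subsum vanishes.

Write $a_3=\alpha a_1+\beta a_2$. If $\alpha\beta\neq0$, then the product of isogenous images of the two curves is a curve, because $\td E_3\le1$. They then have infinite stabilizers and are cosets, a contradiction. So we may assume that $a_1=da$ and $a_3=db$, with $a\neq b$ standard and $d\in\sN$. The locus of $P^d$ over $\Omega$ is a curve on which $p_a$ and $p_b$ vanish, and it lies in a two-dimensional coset. This is impossible in $\PP^2$, and contradicts Lemma~\ref{lemma:curve}\,(1) in $\PP^3$.

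\medskip
Case $\ell=3$. We claim that $\td E\ge3$. If $r=3$, then $\dim E=6$ and $\delta(E)\le3$. If $r=2$, then $\delta(E)\le2$, and it suffices to show that $\dim(E_1\cap E_2)\le1$. Two relations $a_1u=a_2u'$ and $a_1v=a_2v'$ in $\calG$ give vectors $u-tu'$ and $v-tv'$ in the line $W$. Their wedge product is zero and $t$ is transcendental, so $u\wedge v=0$. This proves the claim.

Suppose three of the exponents have standard ratios, and write them as $da,db,dc$ with $a,b,c$ standard. The point $Q_j$ belonging to the fourth exponent has transcendence degree at most $2$. So the locus of $P^d$ has positive dimension, and is a curve since it lies on distinct Fermat surfaces. Lemma~\ref{lemma:curve}\,(2) now contradicts condition (3).

Thus, for each $i$, there are two other indices $j,k$ with $a_j/a_i$ and $a_k/a_i$ nonstandard. We may write $a_k=\alpha a_j+\beta a_i$ with $\alpha\neq0$. By (c), $Q_j$ has transcendence degree at most $1$ over $\Omega(E_i)$. It follows that $\td E=3$ and that every $Q_i$ is generic in $\Pi$ over $\Omega$. In particular all ratios $a_i/a_j$ with $i\neq j$ are nonstandard.

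Write $a_j=m_{j1}a_1+m_{j2}a_2$ with $m_j\in\QQ^2$. The derivations of $\Omega(E)$ over $\Omega$ give a three-dimensional space of vectors $(\partial\log Q_1,\partial\log Q_2)$, inside a space of dimension six. It is annihilated by the four covectors $m_j\otimes Q_j$, which are therefore linearly dependent. Hence some $Q_i$ is a linear combination of the other three.

Let $\partial$ be a nonzero derivation of $\Omega(E)$ over $\Omega(E_i)$, and fix $j\neq i$. For each $k\neq i$, the vector $\partial\log Q_k$ is a nonzero multiple of $\partial\log Q_j$. So $\partial\log Q_j$ is orthogonal to all of these $Q_k$, and hence to $Q_i$. In other words, the form
\[
\sum_{s=1}^4Q_{i,s}\,d\log Q_{j,s}
\]
vanishes on the locus of $Q_j$ over $\Omega(E_i)$, which is a curve. Taking the residue at a branch centered on a coordinate plane gives $\sum_sw_sQ_{i,s}=0$, for integers $w_s$ that are not all equal. This is impossible, since $Q_i$ is generic in $\Pi$.
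\end{proof}

\section{Multiplicative rank and transcendence degree}
\label{section:rank}

We now prove Theorem~\ref{theorem:rank}. We sort the coordinates by the order of magnitude of their heights, and consider the real characters whose height is negligible. Lemma~\ref{lemma:large} treats the unbounded heights, and Lemma~\ref{lemma:bounded} brings in the bounded ones.

The use of widely separated scales comes from Vojta, Faltings, and R\'emond \cite{Vo,Fa,Re}. Real characters are combined with Ax's theorem in \cite{Ha}, and with tropical geometry in \cite{Ha2}. The auxiliary relation in Lemma~\ref{lemma:large} is in the spirit of \cite{AMZ}, and the gain of $\log q$ in Lemma~\ref{lemma:bounded} is in the spirit of \cite{Do,AD}.

We write $O(u)$ for a quantity bounded by a standard multiple of $u$, and $o(u)$ for an infinitesimal multiple of $u$. Constants $c,C>0$ are standard. Sums over $v$ run over the places of an internal number field, normalized so that the product formula holds and $h(\alpha)=\sum_v\log\max\{1,|\alpha|_v\}$. The height of a polynomial is the projective height of its coefficient vector.

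We use the product theorem of Faltings \cite{Fa} in the following form.

\begin{theorem}
\label{theorem:product}
Given positive integers $e_1,\dots,e_m$ and $\epsilon>0$, there is a constant $C$ with the following property. Let $d_j$ be integers with $d_j\ge Cd_{j+1}$ and $d_m\ge C$. Let $G\neq0$ be a polynomial over a number field $k$, in $m$ groups of $e_1,\dots,e_m$ variables, of degree at most $d_j$ in the $j$-th group. Suppose that $\partial^\kappa G$ vanishes at the algebraic point $(z_1,\dots,z_m)$ whenever $\sum|\kappa_j|/d_j\le\epsilon$. Then some $z_j$ is a zero of a polynomial $g\neq0$ over $k$ with
\[
\deg g\le C\qquad\text{and}\qquad d_jh(g)\le C(d_1+h(G)).
\]
\end{theorem}

This follows from the explicit version of Evertse \cite{Ev}: use the Chow form to pass from a proper factor of his product subvariety to a hypersurface, and take a norm down to $k$. For $m=1$, add an idle variable and give it a value of large degree.

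A \emph{system} $y$ consists of scales $1=H_0,H_1,\dots,H_s$ in $\sN$ with $H_{j-1}=o(H_j)$, and tuples $y_j\in(\KK^\times)^{n_j}$ whose entries have height $O(H_j)$. We allow $n_j=0$, and call $j$ the \emph{level}. On $\RR^\bn:=\bigoplus_j\RR^{n_j}$ define the seminorm
\[
\|\chi\|_y:=\text{the standard part of }\ \frac12\sum_v\Big|\sum_j\frac{\langle\chi_j,\log|y_j|_v\rangle}{H_j}\Big|.
\]
Let $K=K(y)$ be its null space. A \emph{graded lattice} is a subgroup $M=\bigoplus M_j$ with each $M_j$ saturated in $\ZZ^{n_j}$. Evaluating bases of the $M_j$ on the $y_j$ gives a system $y^M$, with null space $K\cap M_\RR$.

We use two choices of algebraically closed fields $k_j\subset\KK$.

\medskip
\emph{Setting} I. Here $n_0=0$, and $k_j$ consists of the elements of height $o(H_j)$.

\emph{Setting} II. Here $k_j$ consists of the elements of height $O(H_j)$ that are algebraic over $\sQ$. By Northcott's theorem, $k_0=\overline{\QQ}$.

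\medskip
In Setting II, entries of $y_j$ that are algebraically independent over $k_j$ are also algebraically independent over $\sQ$. Indeed, the rational polynomials of a given degree that vanish at a point are the solutions of a Galois-stable linear system, whose rows are the conjugates of a vector of monomials. By Cramer's rule, the solution space has a rational basis of height $O(H_j)$.

In either setting, let $Y_j\subseteq\GG_m^{n_j}$ be the locus of $y_j$ over $k_j$, and let $e_j$ be its dimension. Put $Y:=\prod Y_j$ and $e:=\sum e_j$, and write $X_i$ for the coordinate functions.

Fix an isomorphism $\KK\cong\CC$, which we use only to define the forms $\omega_\chi:=\sum\chi_i\,dX_i/X_i$ on $Y$ for $\chi\in\RR^\bn$. For a subspace $V\subseteq\RR^\bn$, let $\rho(V)$ be the rank over $\CC(Y)$ of the $\omega_\chi$ with $\chi\in V$, and put
\[
\nul V:=\dim V-\rho(V).
\]
This is nondecreasing in $V$. For a graded lattice $M$, the number $e(M):=\rho(M_\RR)$ is the sum over $j$ of the transcendence degrees of $y_j^{M_j}$ over $k_j$.

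\begin{lemma}
\label{lemma:ax}
For each subspace $V\subseteq\RR^\bn$, there is a graded lattice $M$ with
\[
\nul V=\nul(V\cap M_\RR)\qquad\text{and}\qquad\rho(V\cap M_\RR)=e(M).
\]
\end{lemma}

\begin{proof}
Every $M$ satisfies $\nul V\ge\nul(V\cap M_\RR)\ge\dim(V\cap M_\RR)-e(M)$. It suffices to find one with $\nul V\le\dim(V\cap M_\RR)-e(M)$.

Let $\calD$ be the space of derivations of $F:=\CC(Y)$ over $\CC$ that are annihilated by the $\omega_\chi$ with $\chi\in V$. It has dimension $e-\rho(V)$. As $Y$ is a product, $\lambda\in(\RR^\times)^{s+1}$ acts on derivations, and on $\RR^\bn$, by multiplying the $j$-th component by $\lambda_j$. Let $F_0$ be the field of constants of $\lambda\calD$, and put
\[
M:=\{\chi\in\ZZ^\bn: X^\chi\in F_0\}=\Big\{\chi\in\ZZ^\bn:\ \sum_j\lambda_j\omega_{\chi_j}\text{ vanishes on }\calD\Big\}.
\]
Choose $\lambda$ outside a countable union of proper subspaces, so that $M$ is graded.

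Take vectors $\chi\in\lambda^{-1}V$ that form a basis modulo $\lambda^{-1}V\cap M_\RR$. Following Ax \cite{Ax}, we check that their forms $\omega_\chi$ are independent in $\Omega_{F/F_0}$. They are closed and vanish on $\lambda\calD$, so they are killed by Lie derivatives along $\lambda\calD$. A shortest relation, normalized to have a coefficient $1$, therefore has coefficients in $F_0$. It reads $\sum c_i\,dX_i/X_i=0$, where $c\in F_0^\bn$ is not in $M\otimes F_0$. Expand $c$ in a $\QQ$-basis of $F_0$ and take residues. This shows that the monomials that occur are algebraic over $F_0$, so that $c\in M\otimes F_0$, a contradiction.

These independent forms vanish on $\lambda\calD$, so
\[
\dim V-\dim(V\cap M_\RR)\ \le\ \td_{F_0}F-\dim\calD\ \le\ (e-e(M))-(e-\rho(V)).\qedhere
\]
\end{proof}

For each $j$, choose a smooth projective model of $Y_j$ over $k_j$, with a simple normal crossing divisor that supports the divisors of the coordinates. A \emph{corner} is a choice, for each $j$, of a point where $e_j$ components of this divisor meet. Local equations $t_j$ of these components are local parameters, and there are expansions
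\[
X^\beta=\gamma^\beta\,t^{\ord\beta}(1+\text{higher terms}).
\]
Here $\gamma_j\in(k_j^\times)^{n_j}$, and $\ord$ is a direct sum of linear maps $\ZZ^{n_j}\to\ZZ^{e_j}$. The \emph{leading term} of a series is its least term in a lexicographic order that compares the exponents of $t_0$ last.

\begin{lemma}
\label{lemma:corner}
If $\rho(K)=e$ and $V\subseteq K$, then there is a corner with $\ord(K)=\RR^e$ and $\dim\ord(V)\ge\rho(V)$.
\end{lemma}

\begin{proof}
We may assume that $e>0$. Choose $\chi^1,\dots,\chi^e\in K$, the first $\rho(V)$ of them in $V$, such that $\omega:=\bigwedge\omega_{\chi^i}$ is nonzero. Let $U$ be the complement of the divisor in the product of the models. By Deligne \cite[\S3.2]{De}, the logarithmic form $\omega$ has a nonzero class in $F^eH^e(U,\CC)$. This class is $(2\pi i)^e$ times a real class, so it also lies in $\overline{F^e}$.

The residue of $\omega$ at a corner is $\pm\det(\ord\chi^i)$. If all of these vanished, the class would lie in $W_{2e-1}$. But $F^e\cap\overline{F^e}\cap W_{2e-1}=0$ in a mixed Hodge structure.
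\end{proof}

Choose $e_j$ coordinates $z_j$ that form a transcendence basis of $k_j(Y_j)$. They give local parameters at $y_j$, since that point is generic. Choose also $y'_j\in Y_j(k_j)$ at which they give local parameters. Let $D^\kappa F$ be the coefficient of $\prod(z_i/z_i(y)-1)^{\kappa_i}$ in the Taylor expansion of $F|_Y$ at $y$.

Fix an internal number field over which $y$, $y'$, and all the preceding data are defined. Then choose a common multiple $R\in\sN$ of the scales, so large that $H_s$ and the discriminant of this field are $o(R)$. Set
\[
d_j:=R/H_j,\qquad\Delta:=\prod_jd_j^{e_j},\qquad\hat\beta:=(\beta_j/d_j)_j.
\]
We use the $\ell^1$-norm $|\cdot|$ on vectors. An internal Laurent polynomial is \emph{admissible} if its exponents satisfy $|\hat\beta|\le3$. Suppose that an internal set of such exponents has every $\hat\beta$ within distance $\eta$ of ${}^*K$. Expanding in a basis of $K$ and the unit vectors gives
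\begin{equation}
\label{equation:thin}
\sum_v\max_\beta\big|\log|y^\beta|_v\big|\ \le\ O(\eta R)+o(R).\tag{$\dagger$}
\end{equation}

At a corner with $\ord(K)=\RR^e$, there is an internal set $\calA$ of exponents such that
\begin{equation}
\label{equation:A}
|\calA|\ge c\Delta,\quad \ord\text{ is injective on }\calA,\quad |\hat\alpha|\le1,\quad\operatorname{dist}(\hat\alpha,{}^*K)=o(1)\quad(\alpha\in\calA).\tag{$\ddagger$}
\end{equation}
To see this, take a linear section $\sigma\colon\RR^e\to K$ of $\ord$. Let $u$ run over the points of the lattice $\ord({}^*\ZZ^\bn)$ with $|\hat u|$ at most a small constant. The real vector $(d_j\sigma(\hat u)_j)_j$ maps to $u$, so it is within $O(1)$ of an integer vector $\alpha$ that maps to $u$.

\begin{lemma}
\label{lemma:taylor}
Let $F$ be an admissible Laurent polynomial.
\begin{enumerate}[\quad\rm(1)]
\item If $|\hat\kappa|=o(1)$, there are $B_v\ge1$ with $\sum_v\log B_v=o(R)$ such that $|D^\kappa X^\beta|_v\le B_v|y^\beta|_v$ for all admissible monomials $X^\beta$.
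\item The condition $F|_Y=0$ is equivalent to $O(\Delta)$ linear equations in the coefficients of $F$. In Setting \emph{I}, these may be taken to have height $o(R)$.
\item Suppose $F|_Y\neq0$. In Setting \emph{I} assume that $h(F)=o(R)$, and in Setting \emph{II} that the coefficients lie in a finite extension of $\sQ$. Then $D^\kappa F\neq0$ for some $\kappa$ with $|\hat\kappa|=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply the implicit function theorem to equations of $Y_j$. This gives Eisenstein's estimate: the Taylor coefficients of order $m$ of $X_i/y_i$ have $v$-adic size at most $r_{j,v}^m$. Here $r_{j,v}\ge1$, and $\sum_v\log r_{j,v}$ is at most a constant times one plus the heights of $y_j$ and the equations.

At finite places the same bound holds for products and inverses. At infinite places, enlarge $r_{j,v}$ by a constant factor. Then, for $0<\epsilon\le1/2$, we have $|X_i/y_i-1|\le\epsilon$ on the polydisc of radius $\epsilon/r_{j,v}$, and Cauchy's inequality applies. We may therefore take
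\begin{equation}
\label{equation:cauchy}
\sum_v\log B_v\ \le\ \sum_j|\kappa_j|\sum_v\log r_{j,v}+2\epsilon\max|\beta|+|\kappa|\log(1/\epsilon).
\end{equation}
For $\kappa\neq0$, take $\epsilon=|\hat\kappa|$. The right side is then $O(R\epsilon\log(1/\epsilon))=o(R)$.

(2) By B\'ezout's theorem, a Laurent polynomial of degree $O(d_j)$ that is nonzero on $Y_j$ has order $O(d_j)$ at $y'_j$. Taking tensor products, $F|_Y=0$ if and only if the Taylor coefficients of $F$ at $y'$ with all $|\kappa_j|\le Cd_j$ vanish. In Setting I, the heights of $y'_j$ and of the equations of $Y_j$ are $o(H_j)$, and each $d_j$ is $o(R)$. So \eqref{equation:cauchy}, applied at $y'$ with $\epsilon=1/2$, gives the height bound.

(3) We may assume that $e>0$, and ignore the levels with $e_j=0$ when applying Theorem~\ref{theorem:product}. Multiplication by the $X_i^{\pm1}$ on the $k_j(z_j)$-vector space $k_j(Y_j)$ is given by matrices over $k_j[z_j]$, divided by a common denominator $g_j$. Take the norm of $F$ to the field generated by the $z_j$, and clear denominators. We obtain an internal polynomial $G(z)\neq0$ of degree $O(d_j)$ in $z_j$. In Setting I it has height $o(R)$, and in Setting II its coefficients lie in a finite extension of $\sQ$.

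No $g_j$ vanishes at $y_j$, so the Cayley--Hamilton theorem shows that $F$ divides $G$ in the local ring of $Y$ at $y$. Suppose that $D^\kappa F=0$ for all $|\hat\kappa|\le\epsilon$, with $\epsilon>0$ standard. Then Theorem~\ref{theorem:product} applies to $G$, and gives a polynomial relation of standard degree among the entries of some $z_j(y)$. Its coefficients have height $o(H_j)$ in Setting I, and are algebraic over $\sQ$ in Setting II. Either conclusion contradicts the algebraic independence of these entries.
\end{proof}

\begin{lemma}
\label{lemma:large}
In Setting \emph{I}, if $\rho(K)=e$, then $K=\RR^\bn$.
\end{lemma}

\begin{proof}
Suppose not. Then some coordinate $T$, of level $j$ say, has $h(T(y))\ge cH_j$. Take a corner as in Lemma~\ref{lemma:corner}, and $\calA$ as in \eqref{equation:A}. Let $L$ be a large standard integer, and put $m:=\lfloor d_j/L\rfloor$. We seek polynomials $F_i$ with exponents in $\calA$, not all zero, such that
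\[
\sum_{i=0}^{L-1}T^{im}F_i=0\qquad\text{on }Y.
\]
By Lemma~\ref{lemma:taylor}\,(2), this imposes at most $C\Delta$ equations of height $o(R)$, where $C$ is independent of $L$. For large $L$ there are at least twice as many unknowns. Siegel's lemma \cite[\S2.9]{BG} gives a nonzero solution of height $o(R)$.

Some $F_i$ is nonzero on $Y$, since $\ord$ is injective on $\calA$. Choose $\kappa$, with $|\hat\kappa|$ minimal, such that some $D^\kappa F_i$ is nonzero. Lemma~\ref{lemma:taylor}\,(3) gives $|\hat\kappa|=o(1)$, and the Leibniz rule gives
\[
\sum_iT(y)^{im}D^\kappa F_i=0.
\]
By \eqref{equation:thin} and Lemma~\ref{lemma:taylor}\,(1), the vector $(D^\kappa F_i)_i$ has projective height $o(R)$. The height of a root of a polynomial exceeds that of the polynomial by at most $\log2$, so $m\,h(T(y))=o(R)$. But $m\,h(T(y))\ge cR/(2L)$.
\end{proof}

\begin{lemma}
\label{lemma:constants}
Let $y$ be a system in which the entries of $y_0$ are standard and multiplicatively independent. Suppose that $K\cap\ZZ^{n_j}=0$ for each $j\ge1$. Let $f_j$ be the transcendence degree of $y_j$ over the field of elements of height $o(H_j)$. Then
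\[
\dim K\le f_1+\dots+f_s.
\]
\end{lemma}

\begin{proof}
Suppose first that $n_0=0$, and work in Setting I. Apply Lemma~\ref{lemma:ax} to $K$. Lemma~\ref{lemma:large}, applied to $y^M$, shows that $M\subseteq K$, so $M=0$. Thus $\nul K=0$, and $\dim K\le e=\sum f_j$.

In general, represent the system by a sequence. Its seminorm, the ratios of its scales, and the heights of the relations that bound the $f_j$ are described by countably many limits along the ultrafilter. Pass to a subsequence along which these are ordinary limits. Every further subsequence then defines a system with the same seminorm and with no larger $f_j$.

Choose $m$ subsequences, each growing so much faster than the last that its unbounded scales dominate all earlier ones. Their levels $j\ge1$ together form a system without level zero, to which the first case applies. By the triangle inequality, its null space contains the image of
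\[
\Big\{(\chi^1,\dots,\chi^m)\in K^m:\ \chi^1_0+\dots+\chi^m_0=0\Big\}
\]
under deletion of the components of level zero. This deletion is injective, because $\|\cdot\|_y$ is a norm on $\RR^{n_0}$ by the $S$-unit theorem. Hence $m\dim K-n_0\le m\sum f_j$. Now take $m>n_0$.
\end{proof}

\begin{lemma}
\label{lemma:bounded}
In Setting \emph{II}, let $\Gamma\subseteq\ZZ^{n_0}$ be the group of characters that are constant on $Y_0$, and put $K^c:=\{\chi\in K:\chi_0\in\Gamma_\RR\}$. Then $\nul K=\nul K^c$.
\end{lemma}

\begin{proof}
We must prove that $\nul K\le\nul K^c$. By Lemma~\ref{lemma:ax}, we may replace $y$ by $y^M$ and assume that $\rho(K)=e$. Take a corner as in Lemma~\ref{lemma:corner}, with $V=K^c$. It suffices to show that $K\cap\ker(\ord)\subseteq K^c$, for then
\[
\nul K=\dim\big(K\cap\ker(\ord)\big)\le\dim K^c-\rho(K^c).
\]
Suppose that $\theta\in K\cap\ker(\ord)$ has $|\theta|=1$ and $\theta_0\notin\Gamma_\RR$.

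We first establish a counting bound. Let $k$ be a finite extension of $\sQ$ over which $Y$ and $\gamma$ are defined. Consider an internal finite family of admissible monomials $g_i$, with coefficients in $k^\times$, such that $\sum_v\max_i\log|g_i(y)|_v\le b$. Let $\mathcal N$ be the number of distinct functions on $Y$ of the form $\sum u_ig_i$, with integers $u_i$ satisfying $\sum|u_i|\le\exp(a)$, where $a\ge0$. We claim that
\begin{equation}
\label{equation:count}
\log\mathcal N\ \le\ C_1\Delta\,\big(a+b+o(R)\big),
\end{equation}
where the standard constant $C_1$ does not depend on the family.

The integer combinations of the $g_i|_Y$ form a lattice, of rank at most $C_1\Delta$ by Lemma~\ref{lemma:taylor}\,(2). Give its real span the quotient of the $\ell^1$-norm, and let $F$ be a shortest nonzero vector, of norm $\lambda$. Choose $\kappa$ as in Lemma~\ref{lemma:taylor}\,(3). At finite places, estimate $D^\kappa F$ using an integer representation of $F$. At infinite places, use a rational representation with $\ell^1$-norm at most $2\lambda$. The product formula and Lemma~\ref{lemma:taylor}\,(1) give
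\[
0\le\log\lambda+b+o(R).
\]
Packing disjoint balls of radius $\lambda/2$ now proves \eqref{equation:count}.

Take $\calA$ as in \eqref{equation:A}. Note that $\gamma$ is a system with the same scales as $y$. We contradict \eqref{equation:count} in each of two cases.

\medskip
Case $\|\theta\|_\gamma>0$. Let $L$ be a large standard integer. Choose an integer vector $\beta\in\ker(\ord)$ within $O(1)$ of $(d_j\theta_j/L)_j$. The leading term of $X^\beta$ is the constant $\xi:=\gamma^\beta$, and
\[
h(\xi)=(\|\theta\|_\gamma+o(1))R/L.
\]
Put $q:=\lfloor\exp(h(\xi))/4\rfloor$. No nonzero integer polynomial with coefficients of absolute value less than $q$ vanishes at $\xi$. Comparing leading terms, we see that the functions
\[
\sum_{\alpha\in\calA}\ \sum_{i=0}^{L-1}u_{\alpha,i}X^{\alpha+i\beta},\qquad0\le u_{\alpha,i}<q,
\]
are distinct. Here $a=\log q+o(R)$, and $b=o(R)$ by \eqref{equation:thin}. So \eqref{equation:count} gives $cL\log q\le C_1(\log q+o(R))$, which is false for $L>2C_1/c$.

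\medskip
Case $\|\theta\|_\gamma=0$. Let $q$ be a large standard integer. By Dirichlet's approximation theorem, there are a standard integer $m\ge1$ and $\chi\in\ZZ^{n_0}\cap\ker(\ord)$ with $|\chi-m\theta_0|\le1/q$. Taking $m$ large ensures that $\chi\notin\Gamma$. Then $\varphi:=(X/\gamma)^\chi$ is a nonconstant power series in $t_0$, with constant term $1$.

Put $L:=\lfloor R/(qm)\rfloor$. For $0\le l\le qL$, choose an integer vector $\beta(l)\in\ker(\ord)$ such that $\beta(l)_0=l\chi$, and $\beta(l)_j$ is within $O(1)$ of $lm\theta_j/H_j$ for $j\ge1$. The power series $\varphi_l:=(X/\gamma)^{\beta(l)}$ reduces to $\varphi^l$ on setting $t_1,\dots,t_s$ equal to zero. For $0\le i\le L$, define
\[
\psi_i:=\sum_lc_{il}\varphi_l,\qquad\text{where}\qquad\sum_lc_{il}T^l=(1-T^q)^i(1-T)^{L-i}.
\]
The leading term of $\psi_i$ is $q^i$ times the leading term of $(1-\varphi)^L$. By uniqueness of expansions in base $q$, the functions
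\[
\sum_{\alpha\in\calA}\ \sum_{i=0}^Lu_{\alpha,i}X^\alpha\psi_i,\qquad0\le u_{\alpha,i}<q,
\]
are distinct. They are integer combinations of the admissible monomials $X^\alpha\varphi_l$, with $a=L\log2+o(R)$.

The rescaled vector $\widehat{\beta(l)}$ is within $L/R+o(1)$ of the line through $\theta$, and this line lies in both $K(y)$ and $K(\gamma)$. Applying \eqref{equation:thin} to $y$ and to $\gamma$, we may take $b=C_2L+o(R)$, with $C_2$ independent of $q$ and $m$. As $q$ and $m$ are standard, $o(R)=o(L)$. So \eqref{equation:count} gives
\[
c\log q\le C_1(\log2+C_2+o(1)),
\]
which is false for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:rank}]
For $H\in\sN$, the characters $\chi\in\ZZ^N$ with $h(w^\chi)=O(H)$ form a saturated subgroup. These subgroups form a chain, which is necessarily finite. After a change of basis, we may therefore regroup $w$ as a system $(w_0,\dots,w_s)$ such that, for $j\ge1$, no nonzero integer vector of level $j$ lies in $K(w)$.

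The multiplicative relations of $w$ over $\sQ$ span a space of dimension $N-\rk w$. Multiply the components of level $j$ by $H_j$, choose an orthonormal basis of the resulting space, and take standard parts. This shows that
\[
\dim K(w)\ge N-\rk w.
\]

For $j\ge1$, let $u_j:=(w_0,\dots,w_{j-1})$, a tuple of length $l_j$ whose entries have height $o(H_j)$. Let $f_j$ be the transcendence degree of $w_j$ over $\QQ(u_j)$. Consider, in Setting II, the system
\[
y_0:=w_0,\qquad y_j:=(u_j,w_j)\quad\text{for }j\ge1.
\]
Its null space is $K=K(w)\oplus\bigoplus_j\RR^{l_j}$, and $\td_\QQ\QQ(w)=e_0+\sum_{j\ge1}f_j$.

By Lemmas~\ref{lemma:bounded} and~\ref{lemma:ax}, there is a graded lattice $M$ with
\[
\dim K-e\ \le\ \nul K\ =\ \nul K^c\ =\ \dim(K^c\cap M_\RR)-e(M).
\]
For $j\ge1$, let $M'_j$ be the image of $M_j$ under deletion of the coordinates belonging to $u_j$, and let $l'_j$ be the rank of the kernel. Let $f'_j$ be the transcendence degree of $w_j^{M'_j}$ over $\QQ(u_j)$.

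The values at $w_0$ of a basis of $\Gamma$ are standard and multiplicatively independent. Apply Lemma~\ref{lemma:constants} to the system consisting of these values and the $w_j^{M'_j}$. Since the elements of $\QQ(u_j)$ have height $o(H_j)$, it gives
\[
\dim(K^c\cap M_\RR)\ \le\ \sum_{j\ge1}(l'_j+f'_j).
\]
On the other hand, adjoin to $k_j(y_j^{M_j})$ first $u_j$ and then $w_j$. These steps raise the transcendence degree by at most $l_j-l'_j$ and $f_j-f'_j$, respectively. Hence
\[
e(M)\ \ge\ \sum_{j\ge1}\big(e_j-(l_j-l'_j)-(f_j-f'_j)\big).
\]
Combining the last three displays gives $\dim K\le e_0+\sum_{j\ge1}(l_j+f_j)$. Therefore
\[
N-\rk w\ \le\ \dim K(w)\ \le\ e_0+\sum_{j\ge1}f_j\ =\ \td_\QQ\QQ(w).\qedhere
\]
\end{proof}

\end{document}
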